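\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newtheorem{definition}{Definition}[section]

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\supp}{\operatorname{Supp}}
\newcommand{\mo}{\mathcal M}
\newcommand{\su}{\mathrm{SU}_2}
\newcommand{\T}{\mathcal T}
\newcommand{\HH}{\mathcal H}
\newcommand{\F}{\mathcal F}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}

\title[Separating twists approximate all small measure-preserving maps]
{Separating Dehn twists approximate all measure-preserving maps between small
subsets of $\su$-character varieties}
\author{Claude}
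\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For a closed surface of genus at least two we find $\delta>0$ with the
following property. Any measure-preserving bijection between two subsets of
volume at most $\delta$ of the $\su$-character variety, commuting with the
changes of sign, is an almost everywhere limit of Dehn twists along separating
curves. The same $\delta$ works for every infinite normal subgroup of the mapping
class group. The proof combines a Solovay--Kitaev scheme near a quaternionic
representation with a study of the supports of the limit transformations.
\end{abstract}

\maketitle

\section{Introduction and statements}

Fix a closed oriented surface $\Sigma$ of genus at least two and write
$\mo=\operatorname{Hom}(\pi_1(\Sigma),\su)/\su$. The symplectic form of
\cite{Go1} defines a probability measure $\mu$ on $\mo$, which is preserved by
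the mapping class group $\Mod(\Sigma)$. The finite group
$Z=\operatorname{Hom}(\pi_1(\Sigma),\{\pm1\})$ also acts on $\mo$, by
multiplication. It commutes with the finite index subgroup
$\Gamma\subset\Mod(\Sigma)$ of classes acting trivially on homology mod $2$.

Goldman \cite{Go3} proved that $\Mod(\Sigma)$ is ergodic, and even weakly mixing,
on $\mo$. In \cite{Go4} he asked about smaller groups. After the work of Goldman
and Xia on the two-holed torus \cite{GX}, Funar and March\'e \cite{FM} obtained
ergodicity and weak mixing for the Johnson subgroup
$\mathcal K(\Sigma)\subset\Gamma$, which is generated by separating Dehn twists.
Bouilly \cite{Bo} treated the Torelli group for compact semi-simple targets.
March\'e and Wolff \cite{MW} showed that almost every orbit of a non-central
normal subgroup is dense in $\mo$.

Ergodicity says that one can move any set of positive volume until it
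\emph{meets} any other. We show that below a fixed volume one can move it
\emph{onto} any other of the same volume, in a prescribed way and with an
arbitrarily small error.

\begin{definition}
A measurable subset of $\mo$ is \emph{symmetric} if it is $Z$-invariant. A
\emph{partial isomorphism} is a $Z$-equivariant measure-preserving bijection
$\phi:A\to B$ between symmetric sets. Its \emph{volume} is $\mu(A)$. Those with
$A=B=\mo$ form a group $\Aut_Z(\mo,\mu)$.
\end{definition}

\begin{theorem}\label{main}
There is $\delta>0$, depending only on $\Sigma$, such that the following holds.
Let $f\in\Gamma$ have infinite order and let $\phi:A\to B$ be a partial
isomorphism of volume at most $\delta$. Then there are $g_n\in\Gamma$ such that
\[ g_nfg_n^{-1}(\rho)\longrightarrow\phi(\rho)
\quad\text{for almost every }\rho\in A.\]
In particular $\phi$ is a limit of Dehn twists along separating curves. It is
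also a limit of elements of any given infinite normal subgroup of $\Mod(\Sigma)$.
\end{theorem}

Equivariance is clearly necessary. There is no assumption on the position or
the shape of $A$ and $B$, and $\phi$ is only measurable. In particular the
symplectic form leaves no constraint on the limits other than the volume.

Because the threshold is uniform, questions about the unitary representations and
the joinings of the action reduce to the same questions for $\Aut_Z(\mo,\mu)$.
For a character $\chi$ of $Z$, let $L^2_\chi$ be the space of functions of mean
zero on $\mo$ on which $Z$ acts by $\chi$.

\begin{theorem}\label{koopman}
Let $N$ be an infinite normal subgroup of $\Gamma$. For every $k\geq1$, the groups
$N$ and $\Aut_Z(\mo,\mu)$ have the same closed invariant subspaces in
$L^2(\mo^k)$, and the same invariant probability measures on $\mo^k$ with
marginals $\mu$. In particular the $L^2_\chi$ are irreducible and pairwise
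inequivalent under $N$. Under $\Mod(\Sigma)$, the space $L^2(\mo)$ has the three
irreducible summands $\C$, $L^2_1$ and $\bigoplus_{\chi\ne1}L^2_\chi$.
\end{theorem}

This consequence contains the weak mixing of all terms of the Johnson filtration
(compare \cite[Question 1]{Bo}) and the decomposition asked for in
\cite[Problem 2.4]{Go4}, both for the group $\su$.

\begin{remark}
As in \cite{FM}, we start near a representation with finite image, where some
twists are close to the identity. Iterated commutators of such analytic maps
were studied by Ghys \cite{Gh}. Rebelo and Roeder \cite{RR} used them to prove
local non-discreteness on Markov surfaces. To reach prescribed limits we adapt
the Solovay--Kitaev scheme \cite{DN} to an infinite dimensional group. We pass
from Hamiltonian to measurable maps by Katok's Basic Lemma \cite{Ka}. The point
map of Section~\ref{supports} is built from supports in the manner of
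Rubin~\cite{Ru}.
\end{remark}

\begin{remark}
The main difficulty is that a sequence of mapping classes which converges on a
small ball is uncontrolled elsewhere. While we arrange one part of $A$ inside the
ball, the rest of $A$ might be forced to stay away from it. This does happen for
the $Z$-translates of the ball, and we must show that nothing else of the kind
occurs.
\end{remark}

The paper follows the steps of the proof. In Section~\ref{flows} we approximate
the Hamiltonian flows attached to a handle. In Section~\ref{supports} we study
the functions which are fixed by all sequences converging to the identity on a
small set. In Section~\ref{traces} we combine several handles and obtain all
measure-preserving maps of a ball. In Section~\ref{gather} we carry an arbitrary
small set into this ball and deduce both theorems.

\section{Hamiltonian flows around the quaternionic character of a handle}
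\label{flows}

For a non-separating simple curve $\gamma$ write
$f_\gamma(\rho)=\operatorname{Tr}\rho(\gamma)=2\cos\theta_\gamma(\rho)$ with
$\theta_\gamma\in[0,\pi]$, and put $t_\gamma=f_\gamma^2$. A \emph{handle} is a
pair $(a,b)$ of simple loops which cross once, at the base point. We use the
following known facts.
\begin{enumerate}
\item The irreducible classes form a connected real analytic manifold, which is
dense and of full measure in $\mo$.
\item With a suitable normalization, the Hamiltonian flow of $\theta_a$ is the
twist flow $\Phi_a^t$. If $\rho(a)=e^{\theta_a\mathbf u}$ with $\mathbf u$ a unit
imaginary quaternion, it replaces $\rho(b)$ by $\rho(b)e^{t\mathbf u}$. The Dehn
twist is $T_a=\Phi_a^{\theta_a}$, and $\Phi_a^\pi\in Z$ (see \cite{Go2,Go3}).
\item The trace functions of multicurves form a basis of the algebra of trace
functions on $\mo$ (see \cite[Theorem 1.1]{CM}). Hence the $t_\gamma$ are
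non-constant and pairwise distinct, and $Z$ acts freely almost everywhere. If
$\gamma$ and $\gamma'$ cannot be made disjoint, then
$\{t_\gamma,t_{\gamma'}\}\not\equiv0$, since $T_\gamma$ moves $\gamma'$.
\item Every measure-preserving bijection of an open symplectic ball or annulus
of finite volume is a limit in measure of compactly supported Hamiltonian
diffeomorphisms (Katok's Basic Lemma \cite{Ka}).
\end{enumerate}
A map between subsets of $\mo$ is \emph{reachable} if it is a limit in measure,
on its domain, of elements of $\Gamma$. As these preserve $\mu$, reachability is
preserved by restrictions, compositions, inverses and limits in measure.

Fix a handle $(a,b)$ and let $\tau=(x,y,z)=(f_a,f_b,f_{ab}):\mo\to\R^3$. The group
$Z$ acts on $\R^3$ by the even changes of sign. Let $Y$ be the quotient and
$\bar\tau:\mo\to Y$ the induced map. The Hamiltonian flow of a function of $\tau$
descends to $\R^3$ and preserves
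\[K=x^2+y^2+z^2-xyz=2+\operatorname{Tr}\rho([a,b]).\]
The function $\zeta=z-e^{-i\theta_a}y$ satisfies $|\zeta|^2=K-x^2$ and
$\zeta\circ\Phi_a^t=e^{it}\zeta$. So $\theta_a$, $q=2\arg\zeta\in\R/2\pi\Z$ and
$K$ are coordinates on the image in $Y$ of $\{0<x<2,\ \zeta\neq0\}$, and
$\{\theta_a,q\}=2$.

\begin{definition}
A \emph{tube} for $a$ is a set $\T=\{\theta_a\in I,\ K\in J\}\subset Y$, where
$I,J$ are open intervals such that $0<\theta_a<\pi/2$ and $x^2<K<4$ on
$\bar I\times\bar J$. It is \emph{flexible} if for every $h\in C_c^\infty(\T)$
the Hamiltonian flow of $h\circ\bar\tau$ is reachable on $\bar\tau^{-1}(\T)$.
\end{definition}

\begin{proposition}\label{flexible}
Let $w\in\R^3$ have non-zero coordinates. There is a neighborhood $W$ of $w$ such
that, for all small $\eps>0$, the image of $\eps W$ in $Y$ lies in a flexible
tube for $a$.
\end{proposition}

\begin{proof}
We may assume $w_1>0$. Define coordinates $p,s$ by
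\[\tilde p=\frac{\pi-2\theta_a}{\eps}=w_1+rp,\qquad
\tilde s=\frac K{\eps^2}=|w|^2+rs .\]
Here $r>0$ is fixed so small that $\tilde p$ and $v=\tilde s-\tilde p^2$ have
positive real parts on the complex domain
$\mathcal D=\{|p|<e^3,\ |s|<e^3,\ |\operatorname{Im}q|<3\}$. For small $\eps$ the
tube $\T=\{|p|<1,|s|<1\}$ contains the image of $\eps W$, for a fixed $W$. We
show that it is flexible.

After multiplying all Hamiltonians by $-4/(\eps r)$, the bracket becomes
$\{F,H\}=F_pH_q-F_qH_p$. The twist $T_\gamma^4$ is the time one map of
$2(\theta_\gamma-\pi/2)^2$. Therefore $T_a^{-4}$, $T_b^{-4}$, $T_{ab}^{-4}$ are
the time one maps of Hamiltonians $\frac{2\eps}r(H_i+O(\eps))$, uniformly on
$\mathcal D$, where
\begin{equation}\label{seeds}
H_1=\tilde p^2,\qquad H_2=\tfrac12v(1-\cos q),\qquad H_3=\tfrac12v(1+\cos q).
\end{equation}

Give the monomial $p^je^{ikq}s^l$ the degree $j+|k|+l$, and put
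\[\Big\|\sum c_{jkl}\,p^je^{ikq}s^l\Big\|_\sigma
=\sum|c_{jkl}|\,e^{\sigma(j+|k|+l)},\qquad 1\le\sigma<3.\]
Hamiltonians are understood to be real at real points. We say that $H$ is
\emph{$(\sigma,\kappa)$-realized} if there is a time dependent Hamiltonian $F_t$,
with $\|F_t-H\|_\sigma\le\kappa$ for $0\le t\le 1$, whose time one map agrees on
$\bar\tau^{-1}(\T)$ with an element of $\Gamma$. Let $Q(\sigma,M,\beta,\alpha)$
denote the following assertion:
\begin{center}
every $H$ of degree $\le M$ with $\|H\|_\sigma\le\alpha$ is
$(\sigma,\beta\alpha)$-realized.
\end{center}
We need two lemmas, which are proved at the end of the section. Their constants
do not depend on $\eps$.

\begin{lemma}\label{calculus}
There is $c\ge1$ such that the following hold for $0<\eta\le1$,
$\sigma-\eta\geq1$, $L=c\eta^{-c}$ and $\alpha\le1/L$.
\begin{itemize}
\item[(i)] If $H_i$ is $(\sigma,\kappa_i)$-realized and
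$\sum(\|H_i\|_\sigma+\kappa_i)\le\alpha$, then $\sum\pm H_i$ is
$(\sigma-\eta,\sum\kappa_i+L\alpha^2)$-realized.
\item[(ii)] If $H,H'$ are $(\sigma,\kappa)$-realized and
$\|H\|_\sigma,\|H'\|_\sigma,\kappa\le\alpha$, then $\{H,H'\}$ is
$(\sigma-\eta,L(\alpha\kappa+\alpha^3))$-realized.
\item[(iii)] For $H$ as in (ii), there is $E$ with $\|E\|_\sigma\le\kappa$ such
that $H+E$ is $(\sigma-\eta,L\alpha^2)$-realized.
\end{itemize}
\end{lemma}

\begin{lemma}\label{SK}
For every large enough constant $A$ the following holds. Let $M\ge100$,
$\beta\le M^{-A}$, $\eta=\log(1/\beta)/M$ and $\sigma-2\eta\ge1$. Then
$Q(\sigma,M,\beta,\beta^3)$ implies $Q(\sigma',2M,\beta^{3/2},\beta^{9/2})$ for
some $\sigma'\in[\sigma-2\eta,\sigma]$.
\end{lemma}

To start the induction, let $\mathfrak a$ be the set of Hamiltonians $H$,
holomorphic on $\mathcal D$, with the following property. Given $\sigma<3$ and
$\beta>0$, for every small enough $t>0$ the Hamiltonian $tH$ is
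$(\sigma,\beta t)$-realized once $\eps$ is small enough in terms of $t$. By
Lemma~\ref{calculus}, $\mathfrak a$ is a Lie algebra, and it is closed under
locally uniform limits. Powers of the twists show that it contains the functions
\eqref{seeds}.

We claim that $\mathfrak a_\C$ contains all holomorphic functions on $\mathcal D$.
Bracketing $v\cos q$ repeatedly with $\tilde p^2$ gives $\tilde p^{2n}v\cos q$
and $\tilde p^{2n+1}v\sin q$. As $\tilde p^2$ is univalent on the disc $|p|<e^3$,
Runge's theorem gives $ve^{\pm iq}\in\mathfrak a_\C$. The bracket of these two
functions is a non-zero multiple of $(v^2)_p$. On functions $F(p,s)e^{\pm iq}$,
the brackets with $\tilde p^2$ and $(v^2)_p$ act, up to non-zero constants, as
the multiplications by $\tilde p$ and $3\tilde p^2-\tilde s$. Since $v$ does not
vanish, all the $F(p,s)e^{\pm iq}$ lie in $\mathfrak a_\C$. Finally
$\{Fe^{\pm iq},e^{ikq}\}=ikF_pe^{i(k\pm1)q}$ yields all the other modes,
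including the zero mode. This proves the claim.

Choose $M_0\ge100$ with $8A\log M_0\le M_0$ and set $\beta_0=M_0^{-A}$. Take a
finite $\beta_0^5$-net in the set of $H$ of degree $\le M_0$ with
$\|H\|_2\le\beta_0^3$. For $H$ in the net, $H/m$ is
$(2+1/M_0,\beta_0^5/m)$-realized if $m$ is large and then $\eps$ is small. Adding
$m$ copies by Lemma~\ref{calculus}(i) gives $Q(2,M_0,\beta_0,\beta_0^3)$ for all
small $\eps$, as $A$ is large. From now on $\eps$ is fixed.

Put $M_n=2^nM_0$ and $\beta_n=\beta_0^{(3/2)^n}$. Then $\beta_n\le M_n^{-A}$ and
$\sum2\log(1/\beta_n)/M_n\le1$. So Lemma~\ref{SK} gives
$Q(\sigma_n,M_n,\beta_n,\beta_n^3)$ for all $n$, with $1\le\sigma_n\le2$. Let
$H\neq0$ have finite degree and put $\lambda_n=\beta_n^3/\|H\|_2$. For large $n$,
$\lambda_nH$ is $(1,\beta_n^4)$-realized by some $g_n\in\Gamma$. As
$\beta_n^4=o(\lambda_n)$, the powers $g_n^{\lfloor t/\lambda_n\rfloor}$ converge
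to the time $t$ map of $H$ along the trajectories which start over $\T$ and stay
in $\{|p|<2\}$. Every $h\in C^\infty_c(\T)$ is a $C^2$ limit of such $H$ on
$\{|p|\le2,|s|\le1\}$. Hence $\T$ is flexible.
\end{proof}

\begin{proof}[Proof of Lemma \ref{calculus}]
The time one map of a small Hamiltonian is analytic over $\{|p|<2,|s|<1\}$. If it
agrees with $g\in\Gamma$ over $\T$, it does so over this larger set, by analytic
continuation along the flow of $q$. We may thus compose these maps as long as the
total displacement is small.

The norm $\|\cdot\|_\sigma$ dominates the supremum on
$\{|p|,|s|<e^\sigma,|\operatorname{Im}q|<\sigma\}$. That supremum dominates a
constant times $\eta^3\|\cdot\|_{\sigma-\eta}$. Let $\phi^t$ be the flow of $F_t$,
where $\|F_t\|_\sigma\le\alpha$. Cauchy's inequalities show that $\phi^t$ moves
the points of the smaller domain by at most $L\alpha$, and that
\[\|G\circ\phi^t-G\|_{\sigma-\eta}\le L\alpha\|G\|_\sigma,\quad
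\Big\|G\circ\phi^t-G-\int_0^t\{F_u,G\}\,du\Big\|_{\sigma-\eta}
\le L\alpha^2\|G\|_\sigma .\]
We use three standard formulas. They are identities between Hamiltonian
isotopies of open sets of $\mo$, and the generators remain functions of $p,q,s$.
If $\psi^t$ is the flow of $F'_t$, then $\phi^t\psi^t$ is generated by
$F_t+F'_t\circ(\phi^t)^{-1}$, and $(\phi^t)^{-1}$ is generated by
$-F_t\circ\phi^t$. If $\phi_u^t$ is the flow of $uF_t$, then the path
$u\mapsto\phi_u^1$ is generated by
$\int_0^1F_t\circ\phi_u^t\circ(\phi_u^1)^{-1}dt$.

The first two formulas give (i). The third allows us to replace $F_t$ by its time
average, with an error quadratic in its norm. This gives (iii). The commutator
of the two paths in (ii) is generated by $\pm2t\{H,H'\}$, up to
$L(\alpha\kappa+\alpha^3)$, and averaging in time gives (ii). In each case we
shrink the domain a bounded number of times, and enlarge $c$ accordingly.
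\end{proof}

\begin{proof}[Proof of Lemma \ref{SK}]
We write $\Lambda$ for powers of $M$ with absolute exponents, which may change
from one occurrence to the next. We apply Lemma~\ref{calculus} in a bounded number
of rounds, each with loss of width $1/M$. Its smallness assumptions hold because
$A$ is large. Such losses change the norms of functions of degree $\le3M$ by
bounded factors only. For $\alpha\le\alpha'\le\beta'\le\Lambda\beta$ we have
\begin{align}
Q(\sigma,N,\beta',\alpha)&\Rightarrow Q(\sigma-\tfrac1M,N,\Lambda\beta',\alpha')
&&(N\le 3M),\label{raise}\\
Q(\sigma,N,\beta',\alpha)&\Rightarrow
Q(\sigma-\tfrac2M,\tfrac32N,\Lambda\beta',\alpha^2/\Lambda)
&&(25\le N\le2M).\label{split}
\end{align}
For \eqref{raise}, divide $H$ into $O(\alpha'/\alpha)$ equal parts and use (i).
For \eqref{split}, note that
\[\{p^je^{ikq}s^l,p^{j'}e^{ik'q}s^{l'}\}
=i(jk'-j'k)\,p^{j+j'-1}e^{i(k+k')q}s^{l+l'}.\]
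Given a monomial of degree $d$ on the right, split the three sums of exponents as
evenly as possible. If $jk'-j'k=0$, replace $(k,k')$ by $(k+1,k'-1)$. This changes
$jk'-j'k$ by $-(j+j')\ne0$. The two factors then have degree at most $d/2+4$.
Taking real and imaginary parts, we see that any $H$ of degree $\le3N/2$ and norm
$\le\alpha^2/\Lambda$ is a sum of at most $\Lambda$ brackets of Hamiltonians of
degree $\le N$ and norm $\le\alpha$. Now apply (ii) and (i).

Let $H$ have degree $\le M/4$ and $\|H\|_\sigma\le\beta^2$. By \eqref{raise} it is
realized with error $\Lambda\beta^3$. By (iii), some $H+E$ with
$\|E\|_{\sigma-1/M}\le\Lambda\beta^3$ is realized with error $\Lambda\beta^4$.
Write $E=E'+E''$, where $E'$ is the part of degree $\le M$. By \eqref{raise}, $E'$
is realized with error $\Lambda\beta^4$. So $H+E''$ is
$(\sigma-3/M,\Lambda\beta^4)$-realized. Put $\sigma_1=\sigma-3/M-\eta$. Since
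$e^{-\eta M}=\beta$,
\[\|E''\|_{\sigma_1}\le\Lambda\beta^4,\qquad
\|H\|_\sigma\le\Lambda\beta^{-1/4}\|H\|_{\sigma_1}.\]
This proves $Q(\sigma_1,M/4,\Lambda\beta^{7/4},\beta^{9/4}/\Lambda)$. Applying
\eqref{split} six times and then \eqref{raise}, we get
$Q(\sigma-\eta-16/M,2M,\Lambda\beta^{7/4},\beta^{9/2})$. For $A$ large we have
$\Lambda\beta^{1/4}\le1$ and $16/M\le\eta$.
\end{proof}

\section{Supports of the limit transformations}\label{supports}

In this section sets, maps and convergence are considered in $\mo/Z$. For
$W\subset\mo/Z$, let $\HH(W)$ be the space of $\xi\in L^2(\mo/Z)$ such that
$g_n\xi\to\xi$ for every sequence $g_n\in\Gamma$ converging in measure to the
identity on $W$. It is a closed sublattice containing the constants, so it is the
$L^2$ space of a $\sigma$-algebra $\F(W)$. This $\sigma$-algebra increases with
$W$ and contains all subsets of $W$. For $E\subset Y$ we write $\HH(E)$ and
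$\F(E)$ when $W=\bar\tau^{-1}(E)$.

Each of the curves $a,b,ab,ab^{-1}$ is the first curve of a handle in the same
one-holed torus. So the tubes for these curves can all be viewed in $Y$.

\begin{proposition}\label{invariance}
Let $\T_\gamma$ be flexible tubes for $\gamma=a,b,ab,ab^{-1}$ and let $C$ be a
compact subset of $D=\bigcap_\gamma\T_\gamma$. Then every $\xi\in\HH(C)$ is
invariant under the twist flow of $a$ on the set $\{t_a\notin t_a(C)\}$.
\end{proposition}

The hypothesis concerns a small region, while the conclusion holds throughout the
character variety.

\begin{proof}
For an open subset $E$ of a tube, let $G(E)$ be the closure in measure of the
group generated by the flows of $h\circ\bar\tau$, $h\in C_c^\infty(E)$. By
partitions of unity and Trotter's formula,
\begin{equation}\label{fragment}
G\Big(\bigcup E_i\Big)\text{ is topologically generated by the }G(E_i).
\end{equation}

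Let $E$ be open in a flexible tube and $u\in G(E)$. Choose $g_n\in\Gamma$
converging to $u$ over $E$. Then $g_n^{-1}g_m$ converges to the identity over $E$
as $n,m\to\infty$. So for $\xi\in\HH(E)$ the sequence $g_n\xi$ has a limit
$u*\xi$, independent of the choice of $g_n$. Replacing $g_n$ by $g_n'g_n$, with
$g_n'$ converging to the identity over $E$, shows that $u*\xi\in\HH(E)$. We obtain
a measure-preserving action of $G(E)$ on $\F(E)$, which is continuous by a diagonal
argument. These actions are compatible with inclusions. On subsets of
$\bar\tau^{-1}(E)$ the action is the natural one. We must understand it on the
complement.

The \emph{support} of a group acting on a measure algebra is the complement of the
largest element all of whose subsets are fixed. It can only decrease when we pass
to an invariant subalgebra. Fix a flexible tube $\T$ and, for open $E\subset\T$,
let $\supp(E)$ be the support of $G(E)$ acting on $\F(\T)$. The next lemma is
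proved below.

\begin{lemma}\label{disjoint}
If $E,E'\subset\T$ are disjoint tubes for the same curve as $\T$, then $\supp(E)$
and $\supp(E')$ are disjoint.
\end{lemma}

Two distinct points of $\T$ can be moved into disjoint tubes by a compactly
supported Hamiltonian flow. Hence they have neighborhoods with disjoint supports.
By \eqref{fragment}, $\supp$ commutes with countable unions. It follows that
there is a measurable map
\[P:\supp(\T)\to\T\quad\text{with}\quad P^{-1}(E)=\supp(E)
\text{ for all open }E\subset\T.\]
Indeed, fix a countable basis of relatively compact open subsets of $\T$. Given
$\rho\in\supp(\T)$, remove from $\T$ all basic sets $E$ with $\rho\notin\supp(E)$.
For almost every $\rho$, at most one point remains, by disjointness. By compactness,
what remains meets $\bar E$ whenever $E$ is basic and $\rho\in\supp(E)$. The
remaining point is $P(\rho)$.

We get a map $P_\gamma$ for each of the four tubes. The twist $T_\gamma$ normalizes
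$\Gamma$ and preserves $\T_\gamma$, so $P_\gamma T_\gamma=T_\gamma P_\gamma$. On
almost every orbit of $\Phi_\gamma$ in $\mo/Z$, the twist is an irrational rotation
whose eigenvalues are powers of $e^{2i\theta_\gamma}$. On such an orbit in the
domain of $P_\gamma$, the function $\theta_\gamma\circ P_\gamma$ is constant. If
$q$ is the angle coordinate of $\T_\gamma$, then $e^{iq}\circ P_\gamma$ is an
eigenfunction with eigenvalue $e^{2i\theta_\gamma\circ P_\gamma}$. Let $C_k$ be the
polynomial with $C_k(2\cos\theta)=2\cos k\theta$. We conclude that
\begin{equation}\label{cheb}
f_\gamma(P_\gamma\rho)=\pm C_k(f_\gamma(\rho))
\end{equation}
for some integer $k=k(\gamma,\rho)\geq0$. We have $k\ge1$, since $f_\gamma\ne\pm2$
on $\T_\gamma$.

Let $S_D$ be the support of $G(D)$ acting on $\F(D)$. For any countable open cover
$(E_i)$ of $D$, \eqref{fragment} shows that $S_D$ lies in
$\bigcup_i\bigcap_\gamma P_\gamma^{-1}(E_i)$. So on $S_D$ the four maps are
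defined and equal to a single map $P$. Apply the identity
$f_{ab}+f_{ab^{-1}}=f_af_b$ at the point $P(\rho)$, lifted to $\R^3$ so that the
signs in \eqref{cheb} are positive for $a$ and $b$. With $(x,y,z)=\tau(\rho)$ we find
\[\pm C_{k_3}(z)\pm C_{k_4}(xy-z)=C_{k_1}(x)\,C_{k_2}(y).\]
There are countably many such equations, and $\tau$ is a submersion almost
everywhere (see the proof of Proposition~\ref{ball}). So for almost every
$\rho\in S_D$ the equation is a polynomial identity. Applying
$\partial_x\partial_z$ gives $k_4=1$. Then $\partial_z$ gives $k_3=1$ and shows
that the two signs agree. Finally $k_1=k_2=1$ and both signs are positive. Thus
$P=\bar\tau$ on $S_D$, which means that
\[S_D\subset\bar\tau^{-1}(D).\]

Now let $\xi\in\HH(C)$, and let $\xi_0\in\HH(\T_a)$ be its restriction to the
complement of $\bar\tau^{-1}(\T_a)$. We have just shown that $G(D)$ fixes $\xi_0$.
The group $G(\T_a\setminus C)$ fixes $\xi$ by the definition of $\HH(C)$, so it
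fixes $\xi_0$. By \eqref{fragment}, $G(\T_a)$ fixes $\xi_0$. The restriction of
$T_a^2\in\Gamma$ to the tube belongs to $G(\T_a)$, so $T_a^2\xi_0=\xi_0$. Hence
$\xi_0$ is invariant under the twist flow. Over $\T_a$, the invariance of $\xi$
under $G(\T_a\setminus C)$ gives its invariance along the circles which avoid $C$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{disjoint}]
Say the tubes are tubes for $a$, and write $\theta=\theta_a$. We first describe
$G(E)$ for a tube $E=\{\theta\in I,K\in J\}$. The flows of $\theta$ and $q$ commute,
and $\Phi_a^\pi$ is trivial on $\mo/Z$. They therefore identify $\bar\tau^{-1}(E)$
with a product $I\times\R/2\pi\Z\times\Xi$, where $K$ is a function on $\Xi$. A
Hamiltonian $h(\theta,q)$ acts on the annulus only. Using Katok's lemma and a
cut-off in $K$, we see that $G(E)$ contains $\psi\times\mathrm{id}$ for every
area-preserving bijection $\psi$ of the annulus. In particular it contains the
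circle action $R_E^t$, equal to $\Phi_a^t$ over $E$ and to the identity elsewhere.

\emph{The group $G(E)$ is topologically perfect, and it is the closed normal subgroup
generated by $R_E$.} Let $N$ be either the closure of the derived subgroup or the
closed normal subgroup generated by $R_E$. The $h\in C_c^\infty(E)$ whose flows lie
in $N$ form a closed ideal $\mathfrak n$ for the bracket. It contains all
$\partial_qh$. In the first case these are brackets. In the second case they are
limits of multiples of $h\circ\Phi_a^t-h\in\mathfrak n$. So $\mathfrak n$ contains
the functions with zero average in $q$. If $u,\chi\in C_c^\infty(I\times J)$ and
$\chi=1$ on the support of $u$, then $\{u\cos q,\chi\sin q\}$ has average
$\partial_\theta u$. So $\mathfrak n$ contains every $h$ with zero integral on each
level of $K$. Any $h$ acquires this property after adding a function whose support
has arbitrarily small measure and is disjoint from that of $h$. Hence $N=G(E)$.

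\emph{Every $\xi\in\HH(\T)$ fixed by $T=T_a^2$ is fixed by $R_E$.} This is Mautner's
argument. Over $\T$, the map $T$ is $q\mapsto q+4\theta$. Cut $I$ into intervals of
length $\pi/2n$ and a shorter remainder. Let $\psi_n\in G(E)$ translate $\theta$ by
$t/2n$, cyclically in each of these intervals. Then $\psi_n\to\mathrm{id}$ and
$\psi_n^{-1}T^n\psi_nT^{-n}\to R_E^t$ in $G(\T)$. Hence
$\|R_E^t*\xi-\xi\|\le\lim2\|\psi_n*\xi-\xi\|=0$. The same holds for $E'$.

We now use the dynamics of $T$ on the whole of $\mo/Z$, where almost all its ergodic
components are irrational rotations of circles. In the factor $\F(\T)$, almost every
component is then a point or again an irrational rotation of a circle. The action
$R_E$ commutes with $T$ and preserves the components, so it acts on them by
rotations. On its support $O$, its orbits are thus the components of $T$.
Consequently $R_{E'}$ fixes every $R_E$-invariant subset of $O$.

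The group $G(E')$ commutes with $R_E$, so it acts on the algebra of these subsets.
The kernel is closed, normal and contains $R_{E'}$, so it is all of $G(E')$.
Therefore $G(E')$ acts on $O$ by rotating the orbits of $R_E$. This action factors
through an abelian group, so it is trivial. In other words $R_E$ acts trivially on
$\supp(E')$. This set is $G(E)$-invariant, so the closed normal subgroup generated
by $R_E$, which is $G(E)$, acts trivially on it as well.
\end{proof}

\section{Non-separating trace functions around a quaternionic representation}
\label{traces}

Call $\rho\in\mo$ \emph{good} for $a$ if, for some handle $(a,b)$, the point
$\bar\tau(\rho)$ lies in a set $D$ as in Proposition~\ref{invariance}. This is an
open condition.

\begin{proposition}\label{ball}
There are non-separating curves $a_1,\dots,a_m$ whose twists generate $\Mod(\Sigma)$,
and an irreducible class $\rho_1$, such that:
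\begin{enumerate}
\item $\rho_1$ is good for every $a_j$;
\item the functions $t_j=t_{a_j}$ take the same values at $\rho$ as at $\rho_1$ only
if $\rho\in Z\rho_1$;
\item $\rho_1$ lies in an open ball $V$, disjoint from its other $Z$-translates,
all of whose measure-preserving bijections are reachable.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\rho_0$ send the standard generators of the first two handles of $\Sigma$ to the
quaternions $\mathbf i,\mathbf j,\mathbf i,\mathbf j$, and the other generators to $1$.
It induces a surjection $\lambda:H_1(\Sigma,\Z/2)\to Q_8/\{\pm1\}=(\Z/2)^2$. Let
$\mathcal C$ be the set of simple curves $\gamma$ with $\lambda(\gamma)\ne0$.

The classes of the curves crossing a given non-separating curve once fill an affine
hyperplane, which spans $H_1(\Sigma,\Z/2)$. This has two consequences. First, every
$a\in\mathcal C$ belongs to a handle $(a,b)$ whose image under $\rho_0$ generates $Q_8$.
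Second, every non-separating $b\notin\mathcal C$ belongs to a handle $(a,b)$ with
$a\in\mathcal C$. Then $T_a^{-1}(b)\in\mathcal C$, so the twists along $\mathcal C$
generate $\Mod(\Sigma)$. We also use the following lemma, proved below.

\begin{lemma}\label{determine}
For almost every $\rho$, if $t_\gamma(\rho')=t_\gamma(\rho)$ for all
$\gamma\in\mathcal C$ then $\rho'\in Z\rho$.
\end{lemma}

By Noetherianity, finitely many of the polynomial equations
$t_\gamma(\rho')=t_\gamma(\rho)$ on the pair $(\rho,\rho')$ imply all of them. Choose
$a_1,\dots,a_m\in\mathcal C$ with this property and whose twists generate
$\Mod(\Sigma)$. Their intersection graph is connected, since otherwise some essential
curve would be disjoint from all of them. By Lemma~\ref{determine} and the constant
rank theorem, the $dt_j$ span the cotangent space almost everywhere.

Complete $a_j$ to a handle with image $Q_8$, and let $\tau_j:\mo\to\R^3$ be its trace
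map. Then $\tau_j(\rho_0)=0$, and we claim that $\tau_j$ is a submersion at $\rho_0$.
The trace map $\su^2\to\R^3$ is a submersion at irreducible pairs. The commutators of
the remaining generators have product $-1$, so these generators do not all commute,
and the product of commutators is a submersion there. Thus the generators of the
handle can be deformed freely, and the claim follows. By analyticity, the trace map
of any handle is a submersion almost everywhere.

Choose a smooth path $\rho(\eps)$ issued from $\rho_0$ such that
$\tau_j(\rho(\eps))=\eps w_j+o(\eps)$, where all coordinates of all $w_j\in\R^3$ are
non-zero. The handles $(b,a)$, $(ab,b^{-1})$, $(ab^{-1},b)$ have trace coordinates
$(y,x,z)$, $(z,y,x)$, $(xy-z,y,x)$. So Proposition~\ref{flexible} applies to all four
curves in each torus, and $\rho(\eps)$ is good for every $a_j$ when $\eps$ is small.
Take $\rho_1$ generic near such a point. Then (1) and (2) hold, $\rho_1$ has trivial
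stabilizer in $Z$, the $dt_j$ span at $\rho_1$, and $\{t_j,t_k\}(\rho_1)\neq0$
whenever $a_j$ and $a_k$ cannot be made disjoint.

We turn to (3). Let $d=\dim\mo$. We may number the curves so that $t_1,\dots,t_d$ are
coordinates at $\rho_1$, and each $t_k$ with $2\le k\le d$ has a non-zero bracket at
$\rho_1$ with an earlier one. Indeed, suppose that a partial list could not be
extended. Then the $dt_j$ in its span would be symplectically orthogonal to all the
other $dt_j$, which contradicts connectedness. The formula
\[\mathcal P\big(u_1(t_1)\cdots u_d(t_d)\big)
=\{u_d(t_d),\{\cdots\{u_2(t_2),u_1(t_1)\}\cdots\}\}\]
defines a linear differential operator with analytic coefficients near $\rho_1$. Its
principal symbol is
\[\prod_{k=2}^d\Big(\xi_k\sum_{j<k}\{t_k,t_j\}\,\xi_j\Big),\]
a non-zero polynomial at $\rho_1$. By the Cauchy--Kovalevskaya theorem for linear
equations, there is a polydisc centered at $\rho_1$ on which $\mathcal PF=H$ has a
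holomorphic solution for every polynomial $H$ in $t_1,\dots,t_d$. Let $V$ be a small
real ball in this polydisc. Expanding $F$ in its Taylor series, we see that the Lie
algebra generated by the functions $u(t_j)$ is dense in $C^\infty(V)$.

Consider the $H\in C^\infty(V)$ whose local flow is reachable on every compact set where
it is defined. By Trotter's formulas they form a closed Lie algebra. For $V$ small it
contains the $u(t_j)$, because on $V$ these agree with compactly supported functions on
flexible tubes. So it is all of $C^\infty(V)$, and Katok's lemma gives (3).
\end{proof}

\begin{proof}[Proof of Lemma \ref{determine}]
View $\Sigma$ as a regular polygon with opposite sides identified and a single vertex.
The loops $c_i$ through the center joining the midpoints of opposite sides generate
$\pi_1(\Sigma)$, give a basis of homology and pairwise form handles. The half turn
$\iota$ inverts each of them. In genus two $\iota$ fixes every simple curve, so it acts
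trivially on $\mo$. In higher genus it moves a non-separating curve $\gamma_0$, and we
may assume $t_{\gamma_0}(\iota\rho)\ne t_{\gamma_0}(\rho)$. We may also assume that
$\theta_\gamma(\rho)/\pi$ is irrational for all non-separating $\gamma$.

Let $(a,b)$ be a handle with $a\in\mathcal C$ and $b\notin\mathcal C$. The sequence
$t_{a^nb}(\rho')-t_{a^nb}(\rho)$ is a linear combination of $1$ and
$e^{\pm2in\theta_a(\rho)}$. It vanishes for odd $n$, hence for all $n$. So
$f_\gamma(\rho')=s_\gamma f_\gamma(\rho)\neq0$, with $s_\gamma=\pm1$, for every
non-separating $\gamma$. The identity $f_{ab}+f_{ab^{-1}}=f_af_b$ then forces
$s_{ab}=s_as_b$ for every handle.

After multiplying $\rho'$ by an element of $Z$, all $c_i$ and $c_ic_j$ have the same
traces under $\rho$ and $\rho'$. So the quaternions $\rho(c_i)$ and $\rho'(c_i)$ have the
same real parts, and their imaginary parts have the same Gram matrix. The imaginary parts
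differ by an element of $\mathrm O_3$, so $\rho'=\rho$ or $\rho'=\iota\rho$ in $\mo$. The
two cases coincide in genus two, and in higher genus $\gamma_0$ excludes the second.
\end{proof}

\section{Transitivity of the action on small subsets of $\mo$}\label{gather}

We keep the notation of Proposition~\ref{ball}. Both theorems will be deduced from the
following statement.

\begin{proposition}\label{reach}
There is $\delta_0>0$ such that every partial isomorphism of volume at most $\delta_0$
is reachable.
\end{proposition}

\begin{proof}
We use two lemmas, which are proved just afterwards.

\begin{lemma}\label{sheets}
If $V_1\subset V$ is a small ball around $\rho_1$ and $U=ZV_1$, then every partial
isomorphism between subsets of $U$ is reachable.
\end{lemma}

\begin{lemma}\label{nohiding}
There is a symmetric set $S\subset U$ of positive volume such that every
$\xi\in\HH(S)$ vanishing on $U$ is zero.
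\end{lemma}

Put $\delta_0=\mu(S)$ and let $A$ be symmetric with $\mu(A)\le\delta_0$. Let
$\nu=\sup_{g\in\Gamma}\mu(gA\cap U)$. We claim that $\nu=\mu(A)$.

Choose a symmetric $S'\subset S$ of volume $\nu$. Let $\mathcal B\subset L^2(\mo/Z)$ be
the closed convex hull of the functions $1_{gA}$, $g\in\Gamma$. Its elements are
non-negative, have integral $\mu(A)$, and have integral at most $\nu$ over $U$. Let
$\mathcal B'$ be the closed convex subset of those equal to $1$ on $S'$. They vanish on
$U\setminus S'$. By Lemma~\ref{sheets} we can rearrange $gA\cap U$ inside $U$, so there
are $g_n\in\Gamma$ with $\mu(S'\setminus g_nA)\to0$. Taking a weak limit shows that
$\mathcal B'$ is not empty.

Let $\xi$ be the unique element of least norm in $\mathcal B'$. Suppose that
$g_n\in\Gamma$ converges to the identity on $S/Z$. Any weak limit point of $g_n\xi$ lies
in $\mathcal B'$ and has norm at most $\|\xi\|$, so it equals $\xi$. Thus $g_n\xi\to\xi$
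weakly, and hence in norm. This shows that $\xi-1_{S'}\in\HH(S)$. This function vanishes
on $U$, so it is zero by Lemma~\ref{nohiding}. Integrating gives the claim.

Let now $\phi:A\to B$ have volume at most $\delta_0$ and let $\eps>0$. By the claim there
are $g,g'\in\Gamma$ sending $A$ and $B$ respectively into $U$, except for sets of volume
at most $\eps$. Applying Lemma~\ref{sheets} to a restriction of $g'\phi g^{-1}$, we see
that $\phi$ is reachable outside a set of volume $2\eps$. As $\eps$ is arbitrary, $\phi$
is reachable.
\end{proof}

\begin{proof}[Proof of Lemma \ref{sheets}]
Weak mixing passes to finite index subgroups, so $\Gamma$ is ergodic on $\mo\times\mo$ by
\cite{Go3}. For each $\omega\in Z\setminus\{1\}$, choose $g_\omega\in\Gamma$ such that the
disjoint sets $V\cap g_\omega^{-1}(\omega V)$ and $V\cap g_\omega^{-1}(V)$ both have positive
volume. Take $V_1$ of smaller volume than all these sets.

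Let $E\subset V_1$ be measurable. By a measure-preserving bijection of $V$, send $E$ into the
first set and $V_1\setminus E$ into the second, and then apply $g_\omega$. The images are
$\omega E_1$ and $E_2$, where $E_1,E_2\subset V$ are disjoint because $g_\omega$ is injective
on $\mo/Z$. Another bijection of $V$, extended equivariantly, brings $E_1$ and $E_2$ back.
So the map equal to $\omega$ on $ZE$ and to the identity on $U\setminus ZE$ is reachable.
Together with the bijections of $V_1$, these maps generate all partial isomorphisms from $U$
onto $U$. Every partial isomorphism between subsets of $U$ extends to one of these.
\end{proof}

\begin{proof}[Proof of Lemma \ref{nohiding}]
Let $S=\bigcap_jt_j^{-1}(I_j)$, where at first $I_j$ is a short closed interval centered at
$t_j(\rho_1)$. By Proposition~\ref{ball}(2) and compactness, $S$ lies in an arbitrarily small
neighborhood of $Z\rho_1$. So we may assume that $S\subset U$ and that
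Proposition~\ref{invariance} applies to each compact set $\bar\tau_j(S)$. The measures
$(t_j)_*\mu$ have no atoms. We can therefore remove a dense open subset from each $I_j$ and
keep $\mu(S)>0$. Now $I_j$ and $t_j^{-1}(I_j)$ are closed and nowhere dense.

Let $\xi\in\HH(S)$ vanish on $U$. By Proposition~\ref{invariance},
\begin{equation}\label{partial}
\xi\text{ is invariant under }\Phi_{a_j}\text{ on }\{t_j\notin I_j\},\qquad 1\le j\le m.
\end{equation}
Let $U'\supset U$ be the largest open set on which $\xi$ vanishes almost everywhere. By
\eqref{partial}, $T_{a_j}^{\pm1}$ sends the dense subset $U'\setminus t_j^{-1}(I_j)$ of $U'$
into $U'$. So the closure of $U'$ is $\Mod(\Sigma)$-invariant, and $U'$ is dense by
ergodicity.

Put $J(\rho)=\{j:t_j(\rho)\in I_j\}$. We show by induction on $n$ that $\xi$ vanishes almost
everywhere on $\{|J|=n\}$. The set $\{J=\emptyset\}$ is open. Near almost every point of it,
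the twist flows span the tangent space. So $\xi$ is locally constant there by
\eqref{partial}, and it is zero because $U'$ is dense.

Suppose $0<|J(\rho)|<m$. Since the intersection graph is connected, there are
$j\notin J(\rho)$ and $k\in J(\rho)$ with $\{t_j,t_k\}\not\equiv0$. For almost every $\rho$,
the analytic function $t_k$ is not constant on the $\Phi_{a_j}$-orbit of $\rho$. As $I_k$ is
nowhere dense and all the $I_l$ are closed, this orbit contains, close to $\rho$, an open arc
on which $J\subset J(\rho)\setminus\{k\}$. By the induction hypothesis and Fubini's theorem,
for almost every orbit $\xi$ vanishes almost everywhere on such arcs. By \eqref{partial} it
vanishes on the orbit. Finally, $\{|J|=m\}=S$ is contained in $U$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We follow the proof of Halmos's conjugacy lemma \cite{Ha}. We may assume $\delta_0\le1/2$,
and we take $\delta=\delta_0/2$. Each non-zero power of $f$ moves some non-separating curve
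$\gamma$, and so changes $t_\gamma$ almost everywhere. Thus $f$ is aperiodic on $\mo/Z$.

Extend $\phi$ to a partial isomorphism of $W=A\cup B$ onto itself. Aperiodic transformations
of $W/Z$ are dense for convergence in measure, so we may assume that $\phi$ is aperiodic on
$W/Z$. Let $n\ge1$. Rokhlin's lemma gives a symmetric set $E$ whose images $\phi^iE$,
$0\le i<n$, are disjoint and cover $W$ up to volume $1/n$. It also gives a symmetric set $E'$
of the same volume whose images $f^iE'$, $0\le i<n$, are disjoint. Choose a partial
isomorphism $u:E'\to E$ and extend it to the tower by $uf^i=\phi^iu$.

By Proposition~\ref{reach}, $u$ is a limit of elements $g_k\in\Gamma$. Then $g_kfg_k^{-1}$
converges in measure to $\phi$ on $\bigcup_{i<n-1}\phi^iE$, which covers $W$ up to volume
$2/n$. A diagonal argument and the passage to a subsequence give convergence almost
everywhere. For the last assertions, note that separating twists lie in $\Gamma$, and that
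every infinite subgroup of $\Mod(\Sigma)$ meets a torsion-free finite index subgroup of
$\Gamma$ non-trivially.
\end{proof}

\begin{proof}[Proof of Theorem \ref{koopman}]
Partition $\mo$ into symmetric cells of volume at most $\delta/2k$, and let
$u\in\Aut_Z(\mo,\mu)$. Suppose that $\xi,\xi'\in L^2(\mo^k)$ are each supported in a product
of cells. Theorem~\ref{main}, applied to the restriction of $u$ to the union of these $2k$
cells, gives $g_n\in N$ with $g_n\xi\to u\xi$ and $g_n\xi'\to u\xi'$. So a bounded operator
$\Theta$ commuting with $N$ satisfies
$\langle\Theta u\xi,u\xi'\rangle=\langle\Theta\xi,\xi'\rangle$. By linearity it commutes with
$u$. Similarly, an $N$-invariant measure with marginals $\mu$ gives the same mass to
$\prod B_i$ and $\prod uB_i$ when each $B_i$ lies in a cell, so it is $u$-invariant. The
converses hold because $N$ acts through $\Aut_Z(\mo,\mu)$.

Identify $\mo$ with $(\mo/Z)\times Z$ up to a null set. The group of all measure-preserving
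bijections of $\mo/Z$ is irreducible on the functions of mean zero, which is the case
$\chi=1$. For $\chi\ne1$ we have $L^2_\chi\simeq L^2(\mo/Z)$, and the maps $\mo/Z\to Z$ act by
all multiplications by $\pm1$-valued functions. An operator in the commutant is then a
multiplication by an invariant function, hence a scalar. The action of
$Z\subset\Aut_Z(\mo,\mu)$ distinguishes the $L^2_\chi$. Finally, $\Mod(\Sigma)$ permutes the
non-trivial characters of $Z$ transitively.
\end{proof}

\begin{remark}
The constant $\delta$ produced by the proof is very small. We have not been able to decide
whether one can take $\delta=1$, that is, whether $\mathcal K(\Sigma)$ is dense in
$\Aut_Z(\mo,\mu)$. The case of compact groups of higher rank is also left open, since
Lemma~\ref{disjoint} uses that the ergodic components of a Dehn twist are circles.
\end{remark}

\begin{thebibliography}{99}
\bibitem{Bo} Y. Bouilly, \emph{On the Torelli group action on compact character
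varieties}, arXiv:2001.08397.
\bibitem{CM} L. Charles and J. March\'e, \emph{Multicurves and regular functions on the
representation variety of a surface in $SU(2)$}, Comment. Math. Helv. 87 (2012), 409--431.
\bibitem{DN} C. Dawson and M. Nielsen, \emph{The Solovay--Kitaev algorithm}, Quantum Inf.
Comput. 6 (2006), 81--95.
\bibitem{FM} L. Funar and J. March\'e, \emph{The first Johnson subgroups act ergodically on
$\su$-character varieties}, J. Differential Geom. 95 (2013), 407--418.
\bibitem{Gh} \'E. Ghys, \emph{Sur les groupes engendr\'es par des diff\'eomorphismes proches
de l'identit\'e}, Bol. Soc. Brasil. Mat. 24 (1993), 137--178.
\bibitem{Go1} W. Goldman, \emph{The symplectic nature of fundamental groups of surfaces},
Adv. Math. 54 (1984), 200--225.
\bibitem{Go2} W. Goldman, \emph{Invariant functions on Lie groups and Hamiltonian flows of
surface group representations}, Invent. Math. 85 (1986), 263--302.
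\bibitem{Go3} W. Goldman, \emph{Ergodic theory on moduli spaces}, Ann. of Math. 146 (1997),
475--507.
\bibitem{Go4} W. Goldman, \emph{Mapping class group dynamics on surface group
representations}, Proc. Sympos. Pure Math. 74 (2006), 189--214.
\bibitem{GX} W. Goldman and E. Xia, \emph{Action of the Johnson--Torelli group on
representation varieties}, Proc. Amer. Math. Soc. 140 (2012), 1449--1457.
\bibitem{Ha} P. Halmos, \emph{Lectures on ergodic theory}, Math. Soc. Japan, 1956.
\bibitem{Ka} A. Katok, \emph{Ergodic perturbations of degenerate integrable Hamiltonian
systems}, Math. USSR Izv. 7 (1973), 535--571.
\bibitem{MW} J. March\'e and M. Wolff, \emph{Transitivity of normal subgroups of the mapping
class group on character varieties}, arXiv:2203.10946.
\bibitem{RR} J. Rebelo and R. Roeder, \emph{Dynamics of groups of automorphisms of character
varieties and Fatou/Julia decomposition for Painlev\'e 6}, arXiv:2104.09256.
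\bibitem{Ru} M. Rubin, \emph{On the reconstruction of topological spaces from their groups of
homeomorphisms}, Trans. Amer. Math. Soc. 312 (1989), 487--538.
\end{thebibliography}

\end{document}
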